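# ENDS AND PASTS IN WIRED MINIMAL SPANNING FORESTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every tree of the wired minimal spanning forest (WMSF) of a quasi-transitive graph has one end a.s., unless the graph itself has two ends. The new case is the nonunimodular one, which was a question of Lyons, Peres and Schramm. We also find the sharp quantitative form of this property. The past of a vertex is the part of its tree that the vertex separates from infinity. On every nonamenable quasi-transitive graph, the probability that the past reaches distance $n$ is of order $n^{-2}$, in the metric of the forest as well as in that of the graph. If the graph is also unimodular, then the probability that the past has at least $n$ vertices is of order $n^{-2/3}$. The results for nonunimodular graphs use only published theorems; the general statements also use two recent theorems on Bernoulli percolation.

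**1. Introduction.** Let $G=(\mathsf V,\mathsf E)$ be an infinite, connected, locally finite graph whose edges carry independent labels $U(e)$, uniform in $[0,1]$. Remove each edge that has the largest label on some cycle or on some bi-infinite simple path. What remains is the *wired minimal spanning forest*, WMSF. All its trees are infinite, and we are interested in how thin they are.

An *end* of a tree is a class of rays, any two of which differ in finitely many vertices. We always assume that $G$ is *quasi-transitive*, that is, $\mathrm{Aut}(G)$ has finitely many orbits on $\mathsf V$. The graph is *unimodular* if $\mathrm{Aut}(G)$ is, and *nonamenable* if the ratio of boundary to volume of finite vertex sets is bounded away from $0$. We write $p_c$ for the critical probability of Bernoulli bond percolation, and $\theta(p_c)=0$ for the absence of infinite critical clusters.

Lyons, Peres and Schramm ([21], Theorem 1.1) proved that all trees of the WMSF have one end when $G$ is unimodular and $\theta(p_c)=0$. The case of $\mathbb Z^d$ is due to Alexander [5], and Aldous and Lyons [4] treated unimodular random networks. It has recently been shown that $\theta(p_c)=0$ whenever $p_c<1$ [23], which settles the unimodular case. The proof in [21] depends on the Mass-Transport Principle, and Question 6.5 there asks what happens without unimodularity. Our first result completes the picture.

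THEOREM 1.1 (One end). *Let $G$ be quasi-transitive. If $G$ does not have two ends, then a.s. every tree of the WMSF has one end. If $G$ has two ends, then the WMSF is a.s. a single tree with two ends.*

See the end of Section 4 for the proof. For the wired uniform spanning forest, unimodularity was removed by Lyons, Morris and Schramm [20] using potential theory.

In a one-ended tree, the ray starting at $x$ is the *future* of $x$. The *past* $\mathrm{Past}(v)$ is the set of vertices whose future contains $v$. Let $h(v)$ and $\mathrm{rad}(v)$ be the largest distance from $v$ to a vertex of its past, measured in the forest and in $G$, respectively. Theorem 1.1 says that these quantities are finite. We determine their tails.

THEOREM 1.2 (Height of the past). *Let $G$ be nonamenable and quasi-transitive. There are $c,C\in(0,\infty)$ such that for all $n\ge1$,*
$$cn^{-2}\le \max_v\mathbf P[\mathrm{rad}(v)\ge n]\le\max_v\mathbf P[h(v)\ge n]\le Cn^{-2}.$$

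See Theorems 4.2 and 4.3 for the proof. The maximum over $v$ is superfluous when $G$ is transitive. It is needed in general, since $G$ may have leaves.

THEOREM 1.3 (Volume of the past). *Let $G$ be nonamenable, quasi-transitive and unimodular. There are $c,C\in(0,\infty)$ such that for all $n\geq1$,*
$$cn^{-2/3}\le\max_v\mathbf P[|\mathrm{Past}(v)|\ge n]\le Cn^{-2/3}.$$

See Theorem 5.2 for the proof. Both theorems apply to every nonamenable Cayley graph. We have not been able to remove unimodularity from Theorem 1.3.

For the wired uniform spanning forest in high dimensions, Hutchcroft [16] found the tails $n^{-1}$ for the height and $n^{-1/2}$ for the volume. For minimal forests, cubic volume growth, with which our exponents are consistent, was known on the Poisson-weighted infinite tree [1, 6, 22]. The recent paper [27] determines the connection probabilities of the forest on high-dimensional lattices. We know of no earlier determination of the tails of the past on graphs with cycles.

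Along a path into the past, the level at which the vertices percolate increases. Such a path therefore runs through a succession of finite supercritical clusters. One such cluster is well understood, by work of Hermon and Hutchcroft [13] and Hutchcroft [17]. The difficulty is that each cluster must be explored in the complement of the earlier ones, which may shield it from infinity. We show that any finite set can be enlarged by a bounded factor so that no shielding occurs outside it. This allows us to pass from one level to the next without mass transport.

**2. Background: invasion and near-critical percolation.** An edge is *$p$-open* if $U(e)\le p$. Let $K_p(x)$ be the $p$-cluster of $x$, regarded as a graph, and let $|K_p(x)|$ be its number of vertices. Let $\mathcal C_p$ be the set of vertices in infinite $p$-clusters, and let $\theta^-(p)$ and $\theta^+(p)$ be the minimum and maximum of $\mathbf P[x\in\mathcal C_p]$ over $x$. An edge *touches* a vertex set if it has an endpoint there. The maximal degree is $\Delta$. The positive constants $c,C$ depend only on $G$ and may change from line to line.

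Let $T_p(x,y)$ be the probability that $x$ and $y$ lie in the same $p$-cluster, and let $\|\cdot\|$ be the operator norm on $\ell^2(\mathsf V)$. Except in the proof of Theorem 1.1, we assume throughout that
$$\|T_p\|<\infty\quad\text{for some }p\in(p_c,1).\tag{2.1}$$
Hutchcroft proved (2.1) for nonunimodular quasi-transitive graphs ([14], Theorem 2.9, based on [15]). It is proved for all nonamenable quasi-transitive graphs in [24]. Fix $\varepsilon_*\in(0,p_c/4)$ such that (2.1) holds at $p_c+3\varepsilon_*$, and put $p_*:=p_c+\varepsilon_*$ and $T:=T_{p_c+3\varepsilon_*}$. For $0<\varepsilon\le\varepsilon_*$, we have
$$\max_x\mathbf E|K_{p_c-\varepsilon}(x)|\le C/\varepsilon,\qquad \theta^-(p_c+\varepsilon)\ge c\varepsilon.\tag{2.2}$$
The first bound is a consequence of the triangle condition, which (2.1) implies; see [3] and the proof of Proposition 2.7 in [14]. The second is the mean-field lower bound [2, 7].

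We use the BK inequality [8] and Reimer's extension [25]: under a product measure on finitely many finite-valued variables, the probability that given events have disjoint witnesses is at most the product of their probabilities. In each application, labels are compared with finitely many thresholds, and a witness consists of finitely many edges and possibly finitely many open rays. Truncating the rays at a large ball reduces this to the finite case.

Let $T^{[\ell]}_p(x,y)$ be the probability that $x$ and $y$ are joined by a $p$-open simple path with at least $\ell$ edges, and write $T^{[\ell]}$ when $p=p_c+3\varepsilon_*$. Let $L_p(x)$ be the supremum of the lengths of $p$-open simple paths from $x$, and put $u_p(\ell):=\max_x\mathbf P[L_p(x)\ge\ell]$.

The following estimates are known for geodesics [17, 19]. We need them for arbitrary simple paths, since paths in the forest need not be geodesics of their clusters.

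LEMMA 2.1. *There is $\beta>0$ such that the following hold for $0<\varepsilon\le\varepsilon_*$ and $\ell\ge1$.*

(a) $\|T^{[\ell]}\|\le Ce^{-c\ell}$.

(b) *The expected number of vertices joined to $x$ by a $(p_c+\varepsilon)$-open path with at most $\ell$ edges is at most $C\ell e^{C\varepsilon\ell}$.*

(c) *$u_{p_c-\varepsilon}(\ell)\le C\ell^{-1}e^{-c\varepsilon\ell}$ and $u_{p_c+3\varepsilon}(\ell)\le C(\varepsilon+\ell^{-1})$. In particular, $\theta^+(p_c+\varepsilon)\le C\varepsilon$ and $\theta(p_c)=0$.*

(d) *In any subgraph of $G$, with $q:=p_c+\varepsilon$,*
$$\mathbf P[L_q(x)\ge\ell,\ |K_q(x)|\le\beta\ell/\varepsilon]\le C\ell^{-1}e^{-c\varepsilon\ell}.$$

PROOF. For integer $\ell$, marking $k$ vertices of a path and using BK gives $\binom\ell kT_p^{[\ell]}\le T_p^{k+1}$ entrywise. Hence $(1+\kappa)^\ell T_p^{[\ell]}\le\sum_{k\ge0}\kappa^kT_p^{k+1}$. Taking $\kappa=1/(2\|T\|)$ proves (a). Using the maximal row sum in place of $\|\cdot\|$, and (2.2), gives
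$$\sum_yT^{[\ell]}_{p_c-\varepsilon}(x,y)\le C\varepsilon^{-1}e^{-c\varepsilon\ell}.\tag{2.3}$$

For (b), put $p':=p_c-\min(1/\ell,\varepsilon_*)$. Given that a path with at most $\ell$ edges is $(p_c+\varepsilon)$-open, it is $p'$-open with probability at least $ce^{-C\varepsilon\ell}$. Now apply (2.2).

For (c), we use the entropy method of [10, 18]. Let $p_c\le p\le p_c+3\varepsilon$. Revealing a cluster one edge at a time shows that the relative entropy of the law of $K_{p_c-\varepsilon}(x)$ with respect to that of $K_p(x)$ is at most $C\varepsilon^2\mathbf E|K_{p_c-\varepsilon}(x)|\le C\varepsilon$. Relative entropy dominates the squared Hellinger distance, so
$$u_p(\ell)\le2u_{p_c-\varepsilon}(\ell)+C\varepsilon.\tag{2.4}$$
A path of length $3\ell$ has at least $\ell$ vertices that split it into two paths of length at least $\ell$. By BK and (2.3),
$$u_{p_c-\varepsilon}(3\ell)\le C(\varepsilon\ell)^{-1}e^{-c\varepsilon\ell}u_{p_c}(\ell).\tag{2.5}$$
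Take $\varepsilon=M/\ell$ with $M$ a large constant. Then $u_{p_c}(3\ell)\le u_{p_c}(\ell)/6+CM/\ell$ for large $\ell$, whence $u_{p_c}(\ell)\le C/\ell$. The first bound in (c) now follows from (2.5) when $\varepsilon\ell\ge3$, and from monotonicity otherwise. The second follows from (2.4).

For (d), note that $q^2\le e^{C\varepsilon^2}(q-2\varepsilon)(q+2\varepsilon)$, and likewise with $1-q$ in place of $q$. Thus, for each graph $K$ with at most $m$ vertices,
$$\mathbf P[K_q(x)=K]^2\le e^{C\varepsilon^2m}\,\mathbf P[K_{q-2\varepsilon}(x)=K]\,\mathbf P[K_{q+2\varepsilon}(x)=K].$$
By Cauchy–Schwarz, the probability in (d) is at most $e^{C\beta\varepsilon\ell}[u_{p_c-\varepsilon}(\ell)u_{p_c+3\varepsilon}(\ell)]^{1/2}$. Use (c) and choose $\beta$ small. $\square$

*Invasion* from $x$ starts with $\{x\}$ and repeatedly adds the edge of least label leaving the current vertex set, together with its other endpoint. The WMSF is the union of the resulting trees. Since $\theta(p_c)=0$, each invasion tree has one end, and all invasion trees in a component of the forest have the same end. See Propositions 3.3 and 3.4 and the first paragraph of the proof of Theorem 3.12 in [21]; unimodularity is not used there.

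We may therefore define the future of $x$ as its ray toward this distinguished end. This defines $\mathrm{Past}$, $h$ and $\mathrm{rad}$ before one-endedness is known. Two facts follow directly from the definition of invasion.

**(F1)** Every finite $p$-cluster has a $p$-open spanning tree contained in the forest.

**(F2)** If $x\in\mathcal C_p$, then the invasion from $x$, and hence the future of $x$, is $p$-open.

**3. Finite clusters outside a finite set.** Throughout this section, $0<\varepsilon\le\varepsilon_*$ and $s:=p_c+\varepsilon/2$. For an induced subgraph $H$ of $G$ and a finite set $S$ of its vertices, put
$$\Psi^H(S):=\sum_{[u,w]\in\mathsf E(H):\ u\in S,\ w\notin S}\mathbf P[w\text{ is in an infinite $s$-cluster of }H\setminus S].$$

The next lemma is the key to iterating over levels. The lower bound on $\Psi^G$ in its proof is from [17]. The enlargement is similar in spirit to Virág's construction of islands [26].

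LEMMA 3.1 (Hulls). *There is a constant $a>0$ with the following property. Call $H$ "$\varepsilon$-exposed" if $\Psi^H(S)\ge a\varepsilon|S|$ for all finite $S$. Then $G$ is $\varepsilon$-exposed, and every finite $B\subset\mathsf V$ lies in a set $\bar B$ such that $|\bar B|\le C|B|$ and $G\setminus\bar B$ is $\varepsilon$-exposed.*

PROOF. Write $\Psi=\Psi^G$. For $u\in S$, let $g(u)$ be the sum of the terms of $\Psi(S)$ that involve $u$; put $g=0$ off $S$. Then $g\le\Delta\theta^+(s)$. Splitting an open ray at its last exit from $S$ and using BK gives
$$\theta^-(s)|S|\le\langle\mathbf 1_S,Tg\rangle\le\|T\|\,|S|^{1/2}\big(\Delta\theta^+(s)\Psi(S)\big)^{1/2}.$$
Hence there is $a>0$ such that $2a\varepsilon|S|\le\Psi(S)\le C\varepsilon|S|$ for all finite $S$.

Put $\Phi(S):=\Psi(S)-a\varepsilon|S|$. Every finite $B'\supset B$ with $\Phi(B')\le\Phi(B)$ satisfies $|B'|\le C|B|$. Let $\bar B$ be such a set of largest cardinality. If $S$ is finite, nonempty and disjoint from $\bar B$, then $\Phi(\bar B\cup S)>\Phi(B)\ge\Phi(\bar B)$. Therefore
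$$a\varepsilon|S|<\Psi(\bar B\cup S)-\Psi(\bar B)\le\Psi^{G\setminus\bar B}(S).\qquad\square$$

Let $V_q(x)$ be the set of vertices invaded from $x$ before the first vertex of $\mathcal C_q$. It is a union of finite $q$-clusters, and it contains every invaded vertex that is not in $\mathcal C_q$. The next lemma is a supermartingale form of a known sprinkling argument; compare Section 2 of [11].

LEMMA 3.2. *Let $b:=a/2$ and $p_c+\varepsilon\le q<1$. In every $\varepsilon$-exposed graph $H$,*
$$\mathbf E\big[e^{b\varepsilon^2|K_q(x)|};\ |K_q(x)|<\infty\big]\le1.\tag{3.1}$$
*In $G$, we have $\mathbf P[|V_q(x)|\ge m]\le e^{-b\varepsilon^2m}$.*

PROOF. We grow a union $S$ of $s$-clusters, starting with that of $x$. If an infinite $s$-cluster is found, we stop and say that the exploration has *escaped*. At each step, choose an untested edge $[u,w]$ with $u\in S$ and $w\notin S$, and test whether it is $q$-open. If it is, add the $s$-cluster of $w$.

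Given the history, the tested label is uniform on $(s,1]$, and the labels in $H\setminus S$ are unexamined. So the step leads to escape with probability at least
$$\lambda:=(q-s)\,\mathbf P[w\text{ is in an infinite $s$-cluster of }H\setminus S].$$
Let $M$ be the exponential of the sum of the values of $\lambda$ so far, and set $M:=0$ upon escape. Since $(1-\lambda)e^\lambda\le1$, this is a supermartingale with initial value at most $1$.

Suppose that at some time there has been no escape and no untested edge leaves $S$. Each edge leaving $S$ was tested when the current set was a subset of $S$, so
$$M\ge e^{(q-s)\Psi^H(S)}\ge e^{b\varepsilon^2|S|}.$$
If $K_q(x)$ is finite, this happens with $S=K_q(x)$. Optional stopping gives (3.1).

For invasion, whenever no untested edge remains, reveal the labels of the edges leaving $S$. Add the $s$-cluster at the other end of the least one, and resume testing. These extra steps do not increase $M$, and the $q$-clusters are completed in the order in which they are invaded. If $|V_q(x)|\ge m$, then $M$ reaches $e^{b\varepsilon^2m}$. Apply the maximal inequality. $\square$

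For $q<r$, a *$(q,r)$-chain from $x$* in $H$ is a sequence of distinct finite $q$-clusters $S_1,\dots,S_k$ of $H$ with $x\in S_1$, together with *links*: for each $i<k$, an edge from $S_i$ to $S_{i+1}$ with label in $(q,r]$. The *graph* of the chain is the union of its clusters and links. Its *length* is the largest length of a simple path from $x$ in this graph.

The links are bridges of the graph of the chain. For each possible chain $\Sigma$ with $k$ clusters and graph $K$, comparing the required states of the edges gives
$$\mathbf P[\Sigma\text{ is a chain}]=\Big(\frac{r-q}q\Big)^{k-1}\mathbf P[K_q(x)=K].\tag{3.2}$$

LEMMA 3.3 (Chains). *There is $\eta\in(0,1)$ such that the following hold.*

(a) *Let $H$ be $\varepsilon$-exposed, $q=p_c+\varepsilon$ and $r=q+\eta\varepsilon$. The expected number of vertices that lie in $(q,r)$-chains from $x$ is at most $C/\varepsilon$. For $\rho\ge1$, the probability that one of these chains has length at least $\rho$ is at most $C\rho^{-1}e^{-c\varepsilon\rho}$.*

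(b) *If $p_*\le q<r\le\min(1,q+\eta)$, then the probability that some $(q,r)$-chain from $x$ in $G$ has length at least $\rho$ is at most $e^{-c\rho}$.*

PROOF. Write $K=K_q(x)$ and $L=L_q(x)$. We begin with (a). By (3.1),
$$\mathbf E[e^{b\varepsilon^2|K|}-1;\ |K|<\infty]\le\theta^+(q)\le C\varepsilon.$$
Since $te^{t/2}\le e^t-1$ for $t\geq0$, it follows that $\mathbf E[|K|e^{b\varepsilon^2|K|/2};|K|<\infty]\le C/\varepsilon$. We claim that, for a sufficiently small constant $c_0>0$,
$$\mathbf E\big[|K|e^{2c_0(\varepsilon L+\varepsilon^2|K|)};\ |K|<\infty\big]\le C/\varepsilon.\tag{3.3}$$
The preceding bound covers the event $\varepsilon L\le1+\varepsilon^2|K|/\beta$. On its complement, $i:=\lfloor\varepsilon L\rfloor$ is at least $1$ and $|K|\le\beta i/\varepsilon^2$. By Lemma 2.1(d), the complement contributes at most
$$\sum_{i\ge1}\beta i\varepsilon^{-2}e^{2c_0(i+1+\beta i)}\cdot C\varepsilon i^{-1}e^{-ci}\le C/\varepsilon.$$
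This proves (3.3).

A chain with graph $K$ whose last cluster contains $y$ is determined by a subset of the bridges that separate $x$ from $y$. There are at most $L$ such bridges. If $\eta\le c_0p_c$, then (3.2) and (3.3) give
$$\mathbf E\sum_{\Sigma}|S_{\rm last}(\Sigma)|\exp\big(c_0\varepsilon\,\mathrm{length}(\Sigma)+c_0\varepsilon^2|S_{\rm last}(\Sigma)|\big)\le C/\varepsilon,\tag{3.4}$$
where the sum is over all chains from $x$. This proves the first assertion.

For the second, Lemma 2.1(c) suffices when $\rho\le8/\varepsilon$. Otherwise put $\ell:=\lfloor\rho/4\rfloor$. Given that a particular $\Sigma$ is a chain, each edge leaving it is $r$-open with probability at most $C\varepsilon$, and the labels of edges not touching it are unaffected. If some chain contains a simple path from $x$ of length at least $4\ell$, then one of the following occurs.

1. Some chain ends in a cluster with more than $\beta\ell/\varepsilon$ vertices. By (3.4), this has probability at most $C\ell^{-1}e^{-c\varepsilon\ell}$.

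2. One of the edges numbered $\ell+1,\dots,2\ell$ of the path is a link. This link leaves the last cluster of a chain of length at least $\ell$. It is followed by an $r$-open path of length $2\ell$ that avoids that chain. By (3.4), the probability is at most $C\varepsilon^{-1}e^{-c\varepsilon\ell}\cdot C\varepsilon\cdot u_r(2\ell)$.

3. Those $\ell$ edges lie in a single cluster with at most $\beta\ell/\varepsilon$ vertices. The path enters this cluster either at $x$ or by an $r$-open edge leaving the last cluster of a shorter chain. By (3.4), the expected number of pairs consisting of a chain and such an edge is at most $C$. Lemma 2.1(d), applied in the complement of the shorter chain, bounds the probability by $C\ell^{-1}e^{-c\varepsilon\ell}$.

Summing the three bounds and using Lemma 2.1(c) proves (a).

For (b), a chain from $x$ is determined by its graph $K$ and a subset of the fewer than $|K|$ bridges of $K$. By (3.2), the probability in question is at most $\mathbf E[(1+\eta/p_c)^{|K|};\ \rho\le|K|<\infty]$. If $\eta\le p_cb\varepsilon_*^2/2$, then (3.1) with $\varepsilon=\varepsilon_*$ bounds this by $e^{-b\varepsilon_*^2\rho/2}$. $\square$

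**4. The height of the past.** Let $J$ be a large integer. For $0\le j\le J$, put
$$\varepsilon_j:=\varepsilon_*(1+\eta)^{j-J},\qquad q_j:=p_c+\varepsilon_j.$$
Continue the sequence by $q_{j+1}:=\min(1,q_j+\eta)$ until it reaches $1$. The number of additional terms does not depend on $J$.

We first study a process that dominates the growth of a past. Fix a vertex $z$ and an index $0\le k<J$. If $K_{q_k}(z)$ is infinite, let all the sets $A_j$ below be empty. Otherwise, let $A_k$ be its vertex set. For $k\le j<J$, let $\mathcal D_j$ be the set of vertices whose $q_j$-cluster is finite and does not contain $z$. Obtain $A_{j+1}$ by adding to $A_j$ all endpoints of $q_{j+1}$-open paths that start in $A_j$ and afterward stay in $\mathcal D_j$. Note that $A_j\subset K_{q_j}(z)$, so every edge between $A_j$ and $\mathcal D_j$ is $q_j$-closed.

Let $X_j(\rho)$ be the event that $\mathcal D_j$ contains a $(q_j,q_{j+1})$-chain of length at least $\rho$ from a vertex that is joined to $A_j$ by a $q_{j+1}$-open edge.

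PROPOSITION 4.1. *For $k\le j<J$ and $\rho\ge8$,*
$$\mathbf E|A_{j+1}|\le C\,\mathbf E|A_j|,\qquad\mathbf P[X_j(\rho)]\le C\varepsilon_j\rho^{-1}e^{-c\varepsilon_j\rho}\,\mathbf E|A_j|.$$

PROOF. Write $\varepsilon=\varepsilon_j$, $q=q_j$ and $r=q_{j+1}$. By induction, $A_j$ is a.s. finite. Fix nonempty finite sets $B_k\subset\dots\subset B_j=B$, and let $Y$ be the event that $A_i=B_i$ for $k\le i\le j$. For every edge touching $B$, condition on whether it is $q_i$-open for each $k\le i\le j$. Call the resulting product measure $\mathbf P'$, and suppose that $\mathbf P'[Y]>0$.

The conditioning then guarantees that $B_k$ is the vertex set of $K_{q_k}(z)$. It also guarantees that each $B_{i+1}\setminus B_i$ consists of finite $q_i$-clusters reached from $B_i$ as required. Hence $Y$ is equivalent, under $\mathbf P'$, to the following statement:

> For each $k\le i<j$, every $w\notin B_{i+1}$ that is joined to $B_{i+1}$ by a $q_{i+1}$-open edge is connected to $z$ or to infinity by a $q_i$-open path.

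These paths lie in $K_q(z)$. Thus $Y$ has a witness that uses no edge touching $\mathcal D_j$.

Let $\bar B$ be given by Lemma 3.1 and put $H:=G\setminus\bar B$. Let $N$ be the set of vertices outside $B$ at distance at most $1$ from $\bar B$, so that $|N|\le C|B|$. Let $F(w,\ell)$ be the event that there is an $r$-open simple path from $B$ to $w$ that has at least $\ell$ edges, starts with a $q$-closed edge and does not return to $B$. By Lemma 2.1(a) and Cauchy–Schwarz, for $\ell\ge1$,
$$\sum_{w\in N}\mathbf P'[F(w,\ell)]\le C\varepsilon|B|e^{-c\ell}.\tag{4.1}$$

Suppose that $Y$ occurs. Let $\gamma$ be an $r$-open simple path that starts in $B$, afterward stays in $\mathcal D_j$, and ends at a vertex $v$ of $H$. Every $q$-cluster of $H$ that $\gamma$ meets is contained in $\mathcal D_j$, and so is finite. The first entrance of $\gamma$ into such a cluster is either from $\bar B$, or from a previously visited cluster of $H$ along an edge with label in $(q,r]$.

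Start with the cluster of $v$ and trace these first entrances backward until one comes from $\bar B$. This produces a $(q,r)$-chain in $H$ that contains $v$ and starts at some $w\in N$. Moreover, $\gamma$ first meets this chain at $w$, arriving from $\bar B$.

The chain is witnessed by the edges of $H$ that touch it. The part of $\gamma$ up to $w$ uses none of these edges, and it witnesses $F(w,1)$. All the edges in these two witnesses touch $\mathcal D_j$. So $Y$, $F(w,1)$ and the existence of the chain have disjoint witnesses. Reimer's inequality, (4.1) and Lemma 3.3(a) yield
$$\mathbf E'[|A_{j+1}|;Y]\le\mathbf P'[Y]\big(|\bar B|+C\varepsilon|B|\cdot C/\varepsilon\big)\le C|B|\,\mathbf P'[Y].$$

Now suppose that $X_j(\rho)$ also occurs. Let $\gamma$ be the edge from $B$ followed by a longest path from the starting vertex in the given chain of $G$. If $\gamma$ is in $\bar B$ at some time $t\ge\rho/2$, then $F(w,\rho/2)$ occurs disjointly from $Y$ for some $w\in N$.

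Otherwise, $\gamma$ has a final segment in $H$ with at least $\rho/4$ edges. Since $\gamma$ never returns to a $q$-cluster of $G$, every link on this segment is a first entrance. Hence the chain of $H$ traced back from the end of $\gamma$ contains the whole segment. In a connected graph containing a simple path of length $m$, every vertex starts a simple path of length at least $m/2$. So this chain has length at least $\rho/8$.

Combining the two cases, we get
$$\mathbf P'[X_j(\rho)\cap Y]\le C\varepsilon|B|\big(e^{-c\rho}+\rho^{-1}e^{-c\varepsilon\rho}\big)\mathbf P'[Y].$$
Average over the conditioning and sum over the sets $B_i$. $\square$

THEOREM 4.2. *Under (2.1), $\mathbf P[h(o)\ge n]\le Cn^{-2}$ for every vertex $o$ and all $n\ge1$.*

PROOF. Say that a vertex has *scale* $-1$ if it lies in $\mathcal C_{q_0}$, and scale $j\ge0$ if it lies in $\mathcal C_{q_{j+1}}\setminus\mathcal C_{q_j}$. Consider a simple path in the forest that leads from $o$ into its past. By (F2), scales are nondecreasing along it, and the edge entering a vertex of scale $j$ is $q_{j+1}$-open. By (F1), the path never returns to a finite cluster that it has left, and it uses open edges while it is inside one. Thus its vertices of scale $j\ge0$ form a path in a $(q_j,q_{j+1})$-chain.

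For a large constant $R\geq2$, chosen below, put
$$\rho_{-1}:=\varepsilon_0^{-1},\qquad\rho_j:=(\varepsilon_0\varepsilon_j)^{-1/2}\quad(0\le j<J),\qquad\rho_j:=R^{j-J+1}\varepsilon_0^{-1/2}\quad(j\ge J).$$
Then $\sum_j\rho_j\le C/\varepsilon_0$, and every $\rho_j\ge\varepsilon_0^{-1/2}\ge8$ when $J$ is large. Since consecutive choices of $J$ change $\varepsilon_0$ by a constant factor, it suffices to prove that
$$\mathbf P\Big[h(o)\ge4\sum_j\rho_j\Big]\le C\varepsilon_0^2.$$
On this event, some path $\mathcal P$ from $o$ into its past has at least $4\rho_j$ vertices of scale $j$ for some $j$. Let $j$ be the least such index for $\mathcal P$.

*Case 1: $j=-1$.* The future of $o$ and the beginning of $\mathcal P$ are edge-disjoint $q_0$-open paths. By BK, this case has probability at most $\theta^+(q_0)u_{q_0}(1/\varepsilon_0)\le C\varepsilon_0^2$.

*Case 2: $0\le j<J$.* We cut $\mathcal P$ at an edge $f=[y,z]$, where $y$ is the endpoint nearer to $o$. Let $i$ be the scale of $o$. If $i=-1$, let $f$ be the first edge of $\mathcal P$ that leaves $\mathcal C_{q_0}$. If $i\ge0$, let $f$ be the first edge of $\mathcal P$ that lies on no $q_i$-open cycle.

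Put $m:=\lceil\varepsilon_0^{-1/2}\rceil$. We discard the event that $i\ge0$ and the first $m$ edges of $\mathcal P$ all lie on $q_i$-open cycles. On that event, some vertex $v$ is joined to $o$ by two edge-disjoint $p_*$-open paths, and also by a $p_*$-open simple path of length $m$. For a small constant $\kappa>0$, Lemma 2.1(a) bounds its probability by
$$\sum_{\mathrm{dist}(o,v)\le\kappa m}T^{[m]}(o,v)+\sum_{\mathrm{dist}(o,v)>\kappa m}T(o,v)^2\le\Delta^{(\kappa m+1)/2}\|T^{[m]}\|+\|T^{[\kappa m]}\|^2\le Ce^{-cm}.$$
This is at most $C\varepsilon_0^2$.

Off the discarded event, $f$ exists, and at least $3\rho_j-1$ vertices of scale $j$ occur on $\mathcal P$ at or after $z$. Let $k$ be the scale of $z$, so $0\le k\le j$. Using the process started from $(z,k)$, define
$$Z_{k,j}:=X_j(\rho_j)\cup\{j=k,\ |K_{q_k}(z)|<\infty,\ L_{q_k}(z)\ge\rho_j\}.$$
Let $Z^f_{k,j}$ be the event that $Z_{k,j}$ occurs when $U(f)$ is replaced by $1$. Then $(1-p_*)\mathbf P[Z^f_{k,j}]\le\mathbf P[Z_{k,j}]$. Lemma 3.3(a) gives $\mathbf E|A_k|\le C/\varepsilon_k$ and bounds the probability of the second event in $Z_{k,j}$. Together with Proposition 4.1, this gives
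$$\mathbf P[Z^f_{k,j}]\le C^{j+1}\varepsilon_0\exp\big(-c(1+\eta)^{j/2}\big).\tag{4.2}$$

For each vertex of $\mathcal P$ at or after $z$ whose scale $l$ is at most $j$, take its $q_l$-cluster in $G\setminus\{f\}$. Let $W$ be the union of these finite clusters. The edges other than $f$ that touch $W$ witness $Z_{k,j}^f$. Indeed, they show that the first cluster is $A_k$ and that each later cluster of scale $l$ lies in $\mathcal D_l$. By induction, they then show that such a cluster lies in $A_{l+1}$. Finally, either $j=k$ and more than $\rho_j$ edges of $\mathcal P$ lie in $A_k$, or the part of $\mathcal P$ of scale $j$ outside $A_k$ gives the chain required in $X_j(\rho_j)$.

We also have $W\subset\mathrm{Past}(z)$. This follows from (F1), because $f$ can be an open edge of one of the corresponding clusters of $G$ only if $l=k=i$, in which case $f$ is a bridge of that cluster. For the same reason, if $i\ge0$, then the $q_i$-cluster of $o$ in $G\setminus\{f\}$ is disjoint from $\mathrm{Past}(z)$. Hence the following events have witnesses disjoint from that of $Z_{k,j}^f$.

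- If $i=-1$: the vertex $o$ starts a $q_0$-open ray and, edge-disjointly, a $q_0$-open path to $y$ of length at most $4/\varepsilon_0$, and $U(f)\in(q_k,q_{k+1}]$. By Lemma 2.1(b), the probabilities summed over $f$ total at most $C\varepsilon_0\cdot\varepsilon_0^{-1}\cdot\varepsilon_k$.

- If $i\ge0$: the vertex $o$ starts a $q_{k+1}$-open ray and is joined to $y$ by two edge-disjoint $p_*$-open paths. Split the ray at its last vertex on these two paths. By BK, the probabilities summed over $f$ total at most $\Delta T^3(o,o)\theta^+(q_{k+1})\le C\varepsilon_k$.

By Reimer's inequality and (4.2), the remaining part of Case 2 has probability at most
$$\sum_{j\ge0}\sum_{k\le j}\varepsilon_k\,C^{j+1}\varepsilon_0\exp\big(-c(1+\eta)^{j/2}\big)\le C\varepsilon_0^2.$$

*Case 3: $j\ge J$.* Let $z$ be the first vertex of $\mathcal P$ of scale $j$. It starts a $(q_j,q_{j+1})$-chain of length at least $\rho_j$. Either $z=o$, or the part of $\mathcal P$ before $z$ lies in $\mathcal C_{q_j}$ and so does not touch the chain. That part consists of segments indexed by $i<j$, where the $i$th is $q_{i+1}$-open and has at most $4\rho_i$ edges.

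Use Lemma 2.1(b) for $i<J$ and the trivial bound $\Delta^{4\rho_i+1}$ for $i\ge J$. Since $\sum_{i<J}(\varepsilon_{i+1}\rho_i+\log\rho_i)\le C\varepsilon_0^{-1/2}$, BK shows that the expected number of endpoints of such paths is at most
$$\exp\Big(C\varepsilon_0^{-1/2}+C\sum_{J\le i<j}\rho_i\Big)\le e^{C\rho_j/R},$$
where $C$ does not depend on $R$. By Reimer's inequality and Lemma 3.3(b), this value of $j$ contributes at most $Ce^{C\rho_j/R-c\rho_j}$. For large $R$, the sum over $j\ge J$ is at most $C\varepsilon_0^2$. $\square$

THEOREM 4.3. *Under (2.1), $\max_v\mathbf P[\mathrm{rad}(v)\ge n]\ge cn^{-2}$ for all $n\geq1$.*

PROOF. It suffices to consider large $n$. Fix a vertex $z$. Under (2.1), the critical cluster of $z$ reaches distance $n$ with probability at least $c_1/n$ for some $c_1>0$; see the discussion following Theorem 1.2 in [17]. Put $q:=p_c+\kappa/n$, where $\kappa>0$ is so small that $\theta^+(q)\le c_1/(2n)$. Let $E_n$ be the event that $K:=K_q(z)$ is finite and reaches distance $n$ from $z$. Then $\mathbf P[E_n]\ge c_1/(2n)$.

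For any vertex $x$ and finite set $S$, BK shows that $x$ starts a $q$-open ray avoiding $S$ with probability at least $\theta^-(q)-\theta^+(q)\sum_{w\in S}T(x,w)$. Conditioning on $K$, we obtain
$$\mathbf P[E_n,\ x\in\mathcal C_q]\ge\theta^-(q)\mathbf P[E_n]-\theta^+(q)\sum_w\mathbf P[E_n,\ w\in K]\,T(w,x).$$
On the event in the sum, take an open simple path of length $n$ from $z$, and consider the vertex at which an open path from $w$ first meets it. One of the two resulting parts of the long path has length at least $n/2$. By BK and Lemma 2.1, the sum is at most
$$u_q(n/2)\,T^3(z,x)+(T^{[n/2]}T^2)(z,x)\le Cn^{-1}T^3(z,x)+Ce^{-cn}.$$
Now $T^3(z,\cdot)\in\ell^2(\mathsf V)$ and $\theta^+(q)\le C\theta^-(q)$. We may therefore fix $x$, independently of $n$, so that $\mathbf P[E_n,\ x\in\mathcal C_q]\ge cn^{-2}$ for large $n$.

Fix a simple path from $z$ to $x$, of length $d$. On the last event, let $v$ be its first vertex in $\mathcal C_q$, and make all its edges before $v$ $q$-open. In the new configuration, $v\in\mathcal C_q$, and an open bridge at $v$ cuts off a finite set containing $K$. By (F2), that set lies in $\mathrm{Past}(v)$, so $\mathrm{rad}(v)\ge n-d$. Since at most $d$ prescribed edges were changed, one of the vertices $v$ of the fixed path satisfies $\mathbf P[\mathrm{rad}(v)\ge n-d]\ge cn^{-2}$. $\square$

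Since (2.1) holds on nonamenable quasi-transitive graphs and $\mathrm{rad}\le h$, Theorem 1.2 follows.

PROOF OF THEOREM 1.1. If $G$ is not unimodular, then (2.1) holds by [14]. By Theorem 4.2, every past is a.s. finite. A ray that does not represent the distinguished end of its tree is eventually contained in a past. So every tree has one end.

Suppose that $G$ is unimodular and does not have two ends. Then it has superlinear growth, so $p_c<1$ by [12], and $\theta(p_c)=0$ by [23]. The conclusion is now Theorem 1.1 of [21].

Finally, suppose that $G$ has two ends. There are disjoint, pairwise nonadjacent translates $F_n$ $(n\in\mathbb Z)$ of a finite connected set that separates the ends, and these tend to the two ends as $n\to\pm\infty$. Every ray meets all sufficiently distant $F_n$ in one direction.

Almost surely, for infinitely many $n$ in each direction, all labels inside $F_n$ are smaller than all labels leaving it. Each such $F_n$ is spanned by a subtree of the forest. Hence two forest rays tending to the same end of $G$ lie in one tree and cannot be disjoint. The forest thus has at most two ends in all.

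If there were two trees, each would tend to just one end of $G$, so only finitely many edges would join them. The least of these edges is not maximal on any cycle. It is not maximal on any bi-infinite path either, since $p_c=1$. It would then belong to the forest, which is absurd. So the forest is a spanning tree, and a spanning tree of $G$ has at least two ends. $\square$

**5. The volume of the past.** In this section, $G$ is unimodular and satisfies (2.1). Let $o$ be a random root, independent of the labels, that charges every orbit and satisfies the Mass-Transport Principle [9]. That is, $\mathbf E\sum_xF(o,x)=\mathbf E\sum_xF(x,o)$ for all nonnegative invariant functions $F$ of two vertices and the labels.

Let $I_m(x)$ be the set of the first $\lfloor m\rfloor$ vertices invaded from $x$. By mass transport, for every vertex $w$,
$$\sum_x\mathbf P[w\in I_m(x)]\le Cm.\tag{5.1}$$

The device of conditioning on one invasion and locating the first contact of a second is also used in [27].

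LEMMA 5.1. *Let $v\in\mathsf V$, $m\ge1$ and $p\le p_*$. Consider pairs $x,x'\in\mathcal C_{p_*}\setminus\{v\}$ such that their futures first meet at $v$, and $v\in I_m(x)\cap I_m(x')\cap\mathcal C_p$. The expected number of such pairs is at most $Cm^2\theta^+(p)$.*

PROOF. Run the invasion from $x$ until it reaches $v$, and let $A$ be the set invaded before $v$. Let $E_x$ be the event that $v\in I_m(x)$ and that the edges used up to then are $p_*$-open. This run examines only edges touching $A$. Replace their labels by independent copies, obtaining an i.i.d. field $U'$ that is independent of the run.

Suppose that $(x,x')$ is one of the pairs. Until they reach $v$, the two invasions stay in the pasts of different neighbors of $v$. Let $y$ be the first vertex invaded from $x'$ that has a neighbor in $A$; it comes no later than $v$. Up to the invasion of $y$, the run from $x'$ is the same for $U$ and $U'$.

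Let $w$ be the last common vertex of the paths from $x'$ to $y$ and to $v$ in the invasion tree of $x'$. Then $w\in I_m(x')$ for the labels $U'$. The paths from $w$ to $y$ and to $v$ are $p_*$-open, and the future of $v$ is $p$-open. These three paths are edge-disjoint. They avoid $A$ and all vertices invaded from $x'$ before $w$, so they use only edges that are unexamined when $w$ is reached.

By BK and (5.1), given the first run, the expected number of possible $x'$ is at most
$$Cm\,\theta^+(p)\sum_{y\text{ adjacent to }A}\ \sum_wT(y,w)T(w,v)\le Cm\,\theta^+(p)\sum_{u\in A}T^3(u,v).$$
For $u\in A$, split the invasion tree of $x$ at the last common vertex $w$ of the paths to $u$ and to $v$. The same reasoning gives
$$\sum_x\mathbf E\Big[\sum_{u\in A}T^3(u,v);E_x\Big]\le Cm\sum_{w,u}T(v,w)T(w,u)T^3(u,v)=Cm\,T^5(v,v)\le Cm.\quad\square$$

THEOREM 5.2. *For all $n\geq1$, we have $cn^{-2/3}\le\mathbf P[|\mathrm{Past}(o)|\ge n]\le Cn^{-2/3}$.*

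PROOF. By mass transport, the expected number of vertices of $\mathrm{Past}(o)$ at each given forest distance from $o$ is $1$. So for every integer $\ell\ge1$, Theorem 4.2 gives
$$\mathbf P[|\mathrm{Past}(o)|\ge n]\le\mathbf P[h(o)\ge\ell]+\ell/n\le C\ell^{-2}+\ell/n.$$
Taking $\ell=\lceil n^{1/3}\rceil$ proves the upper bound. It also shows that
$$\mathbf E[|\mathrm{Past}(o)|;\ |\mathrm{Past}(o)|<t]\le Ct^{1/3}\qquad(t>0).\tag{5.2}$$

For the lower bound, we use a second moment. Let $I$ be a large integer and $\varepsilon:=2^{-I}\varepsilon_*$. For $0\le i\le I$, put
$$\delta_i:=2^i\varepsilon,\qquad p_i:=p_c+\delta_i,\qquad m_i:=\Lambda2^{i/2}\delta_i^{-2}.$$
Call $x$ *good* if $x\in\mathcal C_{p_*}$ and $|V_{p_i}(x)|\le m_i$ for all $i<I$. By Lemma 3.2, we may fix $\Lambda\ge1$, independently of $I$, so that every vertex is good with probability at least $2\alpha:=\theta^-(p_*)/2$.

Let $x=x_0,x_1,\dots$ be the future of $x$. We claim that there is a constant $k$ such that, with $\ell:=\lfloor1/\delta_k\rfloor$ and $I$ large,
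$$\mathbf P[x\text{ is good},\ x_\ell\in\mathcal C_{p_0}]\le\alpha.\tag{5.3}$$

The event $x\in\mathcal C_{p_k}$ has probability at most $C\delta_k$. Off this event, the future of a good $x$ enters $\mathcal C_{p_k}$ along an edge $[u,v]$ with label in $(p_i,p_{i+1}]$ for some $k\le i<I$. By (F2), $u\notin\mathcal C_{p_i}$, so $u\in I_{m_i}(x)$. Each label is uniform when the invasion first examines it. Hence the expected number of edges that touch $I_{m_i}(x)$ and have label in this interval is at most $\Delta m_i\delta_i$.

The future of $v$ avoids all vertices invaded before $v$, so its labels are unexamined when $v$ is reached. Suppose that $x_\ell\in\mathcal C_{p_0}$. Then either this future is $p_0$-open, or it consists of a $p_k$-open path of length at most $\ell$, an edge with label in $(p_0,p_k]$, and a $p_0$-open ray. Given the invasion up to $v$, BK and Lemma 2.1(b) bound the probability that such a ray exists among the unexamined edges by $\theta^+(p_0)(1+C\ell\delta_k)\le C\varepsilon$.

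The left side of (5.3) is therefore at most
$$C\delta_k+C\varepsilon\sum_{i\ge k}m_i\delta_i\le C\delta_k+C\Lambda2^{-k/2},$$
with $C$ independent of $k$. Choosing first $k$ and then $I$ large proves (5.3).

Let $W$ be the number of good $x$ such that $o\in\{x_0,\dots,x_\ell\}$, and set $W:=0$ if $o\in\mathcal C_{p_0}$. Mass transport and (5.3) give $\mathbf EW\ge\alpha\ell$.

Let $Q(v)$ be the number of ordered pairs of good vertices whose futures first meet at $v$, and set $Q(v):=0$ if $v\in\mathcal C_{p_0}$. Then $W^2$ is at most the sum of $Q(v)$ over those $v\in\mathrm{Past}(o)$ within forest distance $\ell$ of $o$. By mass transport, $\mathbf EW^2\le(\ell+1)\mathbf EQ(o)$.

If $Q(o)>0$, then $o\in\mathcal C_{p_{i+1}}\setminus\mathcal C_{p_i}$ for some $0\le i<I$. In that case $o\in I_{m_i}(x)$ for every good $x$ in its past. Use Lemma 5.1, and use (5.1) for the pairs that include $o$ itself. This gives
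$$\mathbf EQ(o)\le C\sum_i(m_i^2\delta_i+m_i)\le C\varepsilon^{-3}.$$
Since $k$ is fixed, we conclude that $\mathbf EW^2\le C\ell^4$.

Finally, $W\le|\mathrm{Past}(o)|$. By (5.2), there is a constant $\kappa>0$ such that $\mathbf E[W;|\mathrm{Past}(o)|<\kappa\ell^3]\le\alpha\ell/2$. By Cauchy–Schwarz,
$$\mathbf P[|\mathrm{Past}(o)|\ge\kappa\ell^3]\ge\frac{(\alpha\ell/2)^2}{\mathbf EW^2}\ge c\ell^{-2}.$$
Successive values of $I$ give values of $\ell$ with bounded ratio, so the lower bound follows for all $n$. $\square$

Since $o$ charges every orbit, this proves Theorem 1.3.

**6. Concluding remarks and questions.** The preprint [23] is used only for the unimodular case of Theorem 1.1, and [24] only to verify (2.1). In particular, the answer to Question 6.5 of [21], and Theorem 1.2 for nonunimodular graphs, depend on neither.

QUESTION 6.1. Does Theorem 1.3 hold without unimodularity? Proposition 4.1 loses a constant factor at each scale. This is harmless for the height, but it would change the volume exponent, for which we relied on the exact first moments supplied by mass transport.

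QUESTION 6.2. Do the bounds for $h$ in Theorem 1.2, and those of Theorem 1.3, hold on $\mathbb Z^d$ for large $d$? Lemma 3.1 fails on amenable graphs, since $\Psi^G(S)$ is at most the size of the edge boundary of $S$.
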